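# Global rigidity of Anosov diffeomorphisms with jointly integrable strong foliations

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $f$ be a $C^{1+\alpha}$ Anosov diffeomorphism of $\mathbb T^d$ with irreducible linear part $A$. Suppose that a strong stable and a strong unstable foliation of $f$ are jointly integrable. We prove that the conjugacy to $A$ linearizes both foliations and is $C^{1+\text{Hölder}}$ along the center. In particular, all center Lyapunov exponents equal those of $A$. The center may have any dimension and may contain both contracting and expanding directions. We assume no bunching, no absolute domination and no closeness to $A$. This strengthens the main theorem of Gogolev and Shi and answers a question of Kalinin and Sadovskaya.

## 1. Introduction

Let $f$ be an Anosov diffeomorphism of $\mathbb T^d$ with linear part $A$. By the Franks–Manning theorem there is a homeomorphism $h$, homotopic to the identity, with $h\circ f=A\circ h$. Put $g=h^{-1}$. We call $A$ *irreducible* if its characteristic polynomial is irreducible over $\mathbb Q$. A *Lyapunov space* of $A$ is the sum of the generalized eigenspaces for all eigenvalues of one modulus.

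Write $m(B)=\|B^{-1}\|^{-1}$. A continuous invariant splitting $E\oplus E'$ is *dominated* if, for some $n\ge1$,
$$\|Df^n|_{E_z}\|\le \tfrac12\, m(Df^n|_{E'_z})\quad\text{for all }z.$$
It is *absolutely* dominated if, for some $n$, the supremum of these norms is smaller than the infimum of these conorms. Throughout, $f$ has a dominated splitting
$$T\mathbb T^d=E^{ss}\oplus E^{ws}\oplus E^{wu}\oplus E^{uu},\tag{1}$$
where $E^s=E^{ss}\oplus E^{ws}$ and $E^u=E^{wu}\oplus E^{uu}$. The bundles $E^{ss}$ and $E^{uu}$ are nonzero. Either weak bundle may be zero. Put $E^c=E^{ws}\oplus E^{wu}$.

The strong foliations $W^{ss},W^{uu}$ are *jointly integrable* if there is a small $\delta>0$ such that $W^{uu}_{loc}(y)$ meets $W^{ss}_{loc}(y')$ whenever $y\in W^{ss}_\delta(z)$ and $y'\in W^{uu}_\delta(z)$. This holds whenever $E^{ss}\oplus E^{uu}$ is tangent to a foliation, because the strong bundles are uniquely integrable.

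### Previous results

Gan and Shi [GaS] related joint integrability to rigidity of the center exponent on $\mathbb T^3$. In higher dimensions, the main theorem of Gogolev and Shi [GS, Theorem 1.2] assumes that $f$ is $C^2$, $A$ is irreducible, $E^{wu}=0$, the domination is absolute, and
$$\|Df|_{E^{ws}_z}\|<m(Df|_{E^{ws}_z})\,m(Df|_{E^u_z})\quad\text{for all }z.\tag{2}$$
It shows that integrability of $E^{ss}\oplus E^u$ forces $E^{ws}$ to have the same finest dominated splitting dimensions and the same Lyapunov exponents as for $A$.

When both weak bundles are nonzero, they prove spectral rigidity if $f$ is $C^1$-close to $A$ and $\dim E^{ws}=\dim E^{wu}=1$ [GS, Theorem 1.5]. They announce one further bunched case on $\mathbb T^6$. They leave the general case open, even for symplectic perturbations on $\mathbb T^6$ with real spectrum.

Kalinin and Sadovskaya [KS] treat $E^{wu}=0$ and sufficiently smooth $f$. They prove regularity of $h$ along the center and smoothness of its center component in two settings: when $f$ is $C^1$-close to $A$, and under the global hypotheses of [GS], including absolute domination and (2). For symplectic perturbations they show that $h$ is smooth if it linearizes both strong foliations. They ask whether joint integrability of $W^{ss}$ and $W^{uu}$ implies this linearization.

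### New results

**Theorem A.** *Let $f$ be a $C^{1+\alpha}$ Anosov diffeomorphism of $\mathbb T^d$, $\alpha>0$, with irreducible linear part $A$ and a dominated splitting (1). Suppose that $W^{ss}$ and $W^{uu}$ are jointly integrable. Then:*

1. *$A$ has a dominated splitting $L^{ss}\oplus L^{ws}\oplus L^{wu}\oplus L^{uu}$ with the same dimensions as (1). The conjugacy $h$ maps $W^{ss}$ and $W^{uu}$ to the linear foliations parallel to $L^{ss}$ and $L^{uu}$.*

2. *Decompose $L^c=L^{ws}\oplus L^{wu}$ into Lyapunov spaces $L_1\oplus\dots\oplus L_k$. There is a dominated splitting $E^c=E_1\oplus\dots\oplus E_k$. The map $g$ is differentiable along $L^c$. Its derivative $\Lambda_x$ is Hölder in $x\in\mathbb T^d$, maps $L_i$ isomorphically onto $E_i(gx)$, and satisfies*
$$Df_{gx}\circ\Lambda_x=\Lambda_{Ax}\circ A|_{L^c}.$$
*In particular, every sum of the $E_i$ is tangent to an invariant foliation. For every invariant measure, all Lyapunov exponents on $E_i$ equal the exponent of $A$ on $L_i$.*

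3. *The $L^c$-component $h^c:\mathbb R^d\to L^c$ of a lift of $h$ is a $C^{1+\text{Hölder}}$ submersion, and $\ker Dh^c=E^{ss}\oplus E^{uu}$. If $f$ is $C^\infty$, so is $h^c$.*

Conversely, conclusion 1 clearly implies joint integrability.

For $E^{wu}=0$, Theorem A removes bunching and absolute domination from the global theorems of [GS] and [KS], and it lowers the regularity to $C^{1+\alpha}$. When both weak bundles are nonzero, it removes the dimension restrictions and the closeness to $A$.

The main new topological ingredient does not assume joint integrability.

**Theorem B.** *If $A$ is irreducible, every continuous function on $\mathbb T^d$ that is constant on the leaves of $W^{uu}$ is constant.*

We do not claim that $W^{uu}$ is minimal. For minimality with one-dimensional center, see [ACW].

**Theorem C.** *Let $f$ be a $C^\infty$ Anosov diffeomorphism of $\mathbb T^d$ preserving a $C^\infty$ symplectic form. Suppose that $A$ is irreducible and all four bundles in (1) are nonzero. Then $W^{ss}$ and $W^{uu}$ are jointly integrable if and only if $h$ is a $C^\infty$ diffeomorphism.*

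This was known for $f$ close to $A$ with one-dimensional weak bundles ([KS], extending [GS, Theorem 1.4]). Section 8 extends Theorem A to perturbations of the reducible automorphisms allowed in the question of [KS].

Several ideas come from earlier work. Lemma 8 develops the comparison with an orbit of extremal contraction used in [GaS, GS]. Section 7 follows [KS] in combining normal forms with dense translations, but it needs a normal form at one fixed point only. Symplectic orthogonality is used as in [GS, KS].

## 2. Preliminaries

We work in $\mathbb R^d$, with lifts such that $fg=gA$ and $g-\mathrm{id}$ is $\mathbb Z^d$-periodic. The stable and unstable spaces $L^s,L^u$ of $A$ have dense images in $\mathbb T^d$, and
$$g(x+L^s)=W^s(gx),\qquad g(x+L^u)=W^u(gx).$$
The maps $g$, $h$, $Df$ and the bundles of any dominated splitting are Hölder. We write $\beta>0$ for a small common exponent. Positive constants $C,c,K$ may change from line to line.

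For a dominated splitting $E^s=E\oplus E'$, with $E'=0$ allowed, $E$ is tangent to an invariant foliation $W$ with uniformly $C^1$ leaves [HPS]. Its closed leafwise balls $W_\delta(z)$ of small radius depend continuously on $z$.

**Lemma 1** (classical). *A path-connected subgroup $G$ of $\mathbb R^d$ is a linear subspace.*

*Proof.* Choose a basis $w_1,\dots,w_b\in G$ of the span of $G$. Choose paths $\gamma_i:\mathbb R\to G$ with $\gamma_i(t+1)=\gamma_i(t)+w_i$. The map $(t_i)\mapsto\sum\gamma_i(t_i)$ is at bounded distance from a linear isomorphism onto the span. By Brouwer's theorem it is onto. ∎

**Lemma 2.** *Suppose that $h(W(z))=h(z)+V$ for a subspace $V$ and all $z$. Then $\dim V=\dim E$, and for $y\in W(z)$,*
$$d_W(y,z)\le C|y-z|,\qquad \operatorname{dist}(y-z,E_z)\le C|y-z|^{1+\beta}.$$
*In particular, this holds for $W=W^s$.*

*Proof.* The map $h:W(z)\to h(z)+V$ is a continuous bijection between manifolds. By Baire's theorem and invariance of domain, the dimensions agree and the map is a homeomorphism.

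Fix a small $\delta$. By uniform continuity of $g$, the set $h(\partial W_\delta(z))$ stays a uniform distance from $h(z)$. So $h(W_\delta(z))$ contains a ball of uniform radius about $h(z)$ in $h(z)+V$. This gives the first inequality for nearby points. For other points, subdivide the segment $[h(z),h(y)]$. The second inequality follows by integrating along a leafwise path, since $E$ is Hölder. ∎

Call a subspace *polynomially dense* if, for some $C,\theta>0$ and all $R\ge1$, its ball of radius $R$ is $CR^{-\theta}$-dense in $\mathbb T^d$.

**Lemma 3.** *If $V$ is dense in $\mathbb T^d$ and $V\otimes\mathbb C$ has a basis with algebraic entries, then $V$ is polynomially dense. This applies to every nonzero invariant subspace of an irreducible $A$.*

*Proof.* Scale the basis so that its entries are algebraic integers in a number field of degree $D$. For $0\ne k\in\mathbb Z^d$, density gives a basis vector $e$ with $k\cdot e\neq0$. The field norm of $k\cdot e$ is a nonzero integer, so $|k\cdot e|\ge c|k|^{-D}$.

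Hence normalized Lebesgue measure $\nu$ on a centered cube of diameter $R$ in $V$ satisfies $|\hat\nu(k)|\le C|k|^D/R$. A rescaled bump function $b$ of integral one, supported in a given $r$-ball, satisfies $\sum_k|\hat b(k)||k|^D\le Cr^{-d-D}$. Thus
$$\int b\,d\nu\ge1-CR^{-1}r^{-d-D},$$
which proves the first assertion.

If $A$ is irreducible, the closure of a nonzero invariant subspace is an invariant subtorus, hence all of $\mathbb T^d$. The eigenvalues are simple, so its complexification is spanned by algebraic eigenvectors. ∎

## 3. Continuous first integrals

Let $\mathcal G=h(W^{uu})$. This is a continuous foliation of $\mathbb R^d$, invariant under $A$ and $\mathbb Z^d$. Put
$$Y=\operatorname{span}\{x'-x:\ x\in\mathbb R^d,\ x'\in\mathcal G(x)\}\subset L^u.$$
The subspace $Y$ is nonzero and $A$-invariant, so Theorem B follows from the next proposition.

**Proposition 4.** *If $Y$ is dense in $\mathbb T^d$, every continuous periodic function $\varphi$ that is constant on the leaves of $\mathcal G$ is constant.*

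*Proof.* A *leaf path* is a path in a leaf of $\mathcal G$. A *leg* is a path $\gamma$ in $Y$ such that $s+\gamma$ is a leaf path for some $s\in L^s$. An *admissible path* is a finite concatenation of legs.

Let $Z\subset Y$ be the set of endpoints of admissible paths starting at $0$. Subpaths and reversals of admissible paths are admissible. So an admissible path either lies in $Z$ or misses $Z$.

Using foliation charts, any leaf path extends to a continuous family of leaf paths parametrized by nearby starting points. Applying this to each leg, with the same vectors $s$, gives:

(∗) *An admissible path starting at $w$ extends to a continuous family of admissible paths, parametrized by their starting points in a neighborhood of $w$ in $Y$.*

The new paths remain in $Y$ by the definition of $Y$.

**Step 1.** *Given $w,w'\in Y$ and $\eta>0$, some admissible path starts at $w$, stays within $\eta$ of the segment $[w,w']$, and ends within $\eta$ of $w'$.*

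Let $b=\dim Y$ and $\eta'=\eta/(2b+2)$. Every leaf path can be cut into pieces of diameter less than $\eta'$. So $Y$ has a basis $w_1,\dots,w_b$ of displacements $\gamma(1)-\gamma(0)$ of such pieces. The reversed pieces have displacements $-w_i$.

Write $w'-w=\sum a_iw_i$. Follow the points $w+\sum\lfloor ta_i\rfloor w_i$, $0\le t\le1$, taking one step $\pm w_i$ at a time. This gives a finite concatenation of *translates* of leaf paths with the required properties for $\eta/2$.

It remains to approximate these translates by legs. Given a leaf path $\gamma$ and $u\in Y$, choose $s\in L^s$ with $s+u$ close to $\gamma(0)$ modulo $\mathbb Z^d$. Continuity of $\mathcal G$ gives a leg starting at $u$ that is as close as we wish to $u+\gamma-\gamma(0)$. Replace the finitely many translates successively in this way.

**Step 2.** Fix a small $\delta>0$. Let $Z_N$ be the set of endpoints of chains $0=u_0,\dots,u_N$ in $Y$ for which
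$$g(s_i+u_i)\in W^{uu}_\delta\big(g(s_i+u_{i-1})\big)\quad\text{for some }s_i\in L^s,\ |s_i|\le N.$$
Each $Z_N$ is compact and $Z=\bigcup_N Z_N$. *We claim that some $Z_N$ has nonempty interior in $Y$.*

Suppose not. We prove the following by induction on $j$.

$(H_j)$ *For every finite simplicial complex $X$ of dimension at most $j$, maps avoiding $Z$ are dense in $C(X,Y)$.*

The case $j=-1$, where $X$ is empty, is trivial. Assume $(H_{j-1})$. Maps avoiding $Z_N$ form an open set. By Baire's theorem, it suffices to prove that they are dense for each $N$.

Fix $\sigma:X\to Y$ and $0<\eta<1$. Let $B\subset Y$ be a closed ball containing the $1$-neighborhood of $\sigma(X)$. Since $Z_N$ is closed and nowhere dense, Step 1 gives, from each $w\in B$, an admissible path of diameter less than $\eta$ ending outside $Z_N$. By (∗), there are a neighborhood $O$ of $w$ and a continuous map
$$\Gamma:O\times[0,1]\to Y$$
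such that each $\Gamma(u,\cdot)$ is such a path starting at $u$. Let $r<\eta$ be a Lebesgue number of the resulting cover of $B$.

Subdivide $X$ so that the image of each simplex has diameter less than $r/3$. By $(H_{j-1})$ and Tietze's theorem, some $\sigma'$ within $r/3$ of $\sigma$ maps the $(j-1)$-skeleton into $Y\setminus Z$.

Let $\Sigma$ be a $j$-simplex. Then $\sigma'(\Sigma)$ lies in one of the sets $O$, with associated map $\Gamma$. Admissible paths starting outside $Z$ miss $Z$, so $\Gamma(\sigma'(\partial\Sigma)\times[0,1])$ misses $Z$. By compactness, $\partial\Sigma$ has an open neighborhood $U$ in $\Sigma$ such that $\Gamma(\sigma'(U)\times[0,1])$ misses $Z_N$.

Choose a continuous $\chi:\Sigma\to[0,1]$ equal to $0$ on $\partial\Sigma$ and to $1$ outside $U$. Put
$$\sigma''(p)=\Gamma(\sigma'(p),\chi(p)),\qquad p\in\Sigma.$$
These maps avoid $Z_N$ and agree with $\sigma'$ on the $(j-1)$-skeleton. Together with $\sigma'$ on that skeleton, they define a map $X\to Y\setminus Z_N$ within $2\eta$ of $\sigma$. This proves $(H_j)$.

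Apply $(H_b)$ to the inclusion of a cube centered at $0$ in $Y$. By Brouwer's theorem, every sufficiently close map takes the value $0\in Z$. This contradiction proves the claim.

**Step 3.** Let $\omega$ be the modulus of continuity of $\varphi$. Along a chain defining $Z_N$ we have $\varphi(A^n(s_i+u_i))=\varphi(A^n(s_i+u_{i-1}))$. Hence
$$\sup_{w\in Z_N}|\varphi(A^nw)-\varphi(0)|\le2N\,\omega\big(N\|A^n|_{L^s}\|\big)\longrightarrow0.$$
For $N$ as in Step 2, the sets $A^nZ_N$ contain balls in $Y$ whose radii tend to infinity. Since $Y$ is dense, these balls become $\varepsilon$-dense in $\mathbb T^d$ for every $\varepsilon>0$. Therefore $\varphi\equiv\varphi(0)$. ∎

## 4. Joint integrability makes the strong foliations linear

**Proposition 5.** *Suppose that $W^{ss}$ and $W^{uu}$ are jointly integrable and $Y$ is dense in $\mathbb T^d$. Then there is an $A$-invariant subspace $V\subset L^s$ with $h(W^{ss}(z))=h(z)+V$ for all $z$.*

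*Proof.* Take $\delta$ from the definition of joint integrability, and put
$$S(x)=h(W^{ss}_\delta(gx))-x\subset L^s.$$
This compact set contains $0$. It depends periodically and continuously on $x$ in the Hausdorff metric. Choose $\varepsilon>0$ such that every $y\in W^{ss}_{loc}(z)$ with $|h(y)-h(z)|\le2\varepsilon$ lies in $W^{ss}_\delta(z)$.

Suppose $gx'\in W^{uu}_\delta(gx)$, and let $a\in S(x)$ with $|a|\le2\varepsilon$. By joint integrability, $W^{uu}_{loc}(g(x+a))$ meets $W^{ss}_{loc}(gx')$. The $h$-image of the intersection point lies in
$$(x+a+L^u)\cap(x'+L^s)=\{x'+a\}.$$
Thus $a\in S(x')$. By symmetry, $S(x)$ and $S(x')$ agree in the closed $2\varepsilon$-ball.

For $|w|\le\varepsilon$, any point of $S(x)$ nearest to $w$ lies in that ball, since $0\in S(x)$. So the continuous periodic function $x\mapsto\operatorname{dist}(w,S(x))$ is constant on the leaves of $\mathcal G$. By Proposition 4 it is constant. Consequently
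$$S_0=\{a\in S(x):|a|\le\varepsilon\}$$
does not depend on $x$.

Cutting leafwise paths into short pieces shows that $h(W^{ss}(gx))-x$ is the set $V$ of finite sums of elements of $S_0$. This set is path-connected and closed under addition. It is symmetric because lying on the same leaf is a symmetric relation. By Lemma 1 it is a subspace. Invariance of $W^{ss}$ gives $AV=V$. ∎

## 5. Splitting off one Lyapunov space

In this section $f$ is $C^{1+\alpha}$, and $E^s=E\oplus E'$ is a dominated splitting with both bundles nonzero. Let $W$ be the foliation tangent to $E$. Assume that $h(W(z))=h(z)+V$ for all $z$, where $V$ is polynomially dense. Put
$$\lambda=\lim_{n\to\infty}\frac1n\log\min_z m(Df^n|_{E'_z})<0.$$
Thus, for every $\varepsilon>0$,
$$\|(Df^n|_{E'_z})^{-1}\|\le C_\varepsilon e^{(-\lambda+\varepsilon)n}.\tag{3}$$

**Proposition 6.** *There are a nonzero $A$-invariant subspace $L\subset L^s$ and a dominated splitting $E'=\hat E\oplus E''$, with $E''$ possibly zero, such that:*

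1. *The eigenvalues of $A|_L$ have modulus $e^\lambda$, and those of $A|_V$ have smaller modulus. If $E''\ne0$, then $m(Df^n|_{E''})\ge C^{-1}e^{(\lambda+c)n}$.*
2. *$h$ maps the foliation tangent to $E\oplus\hat E$ to the linear foliation parallel to $V\oplus L$.*
3. *$g$ is differentiable along $L$. Its derivative is Hölder in $x$ and maps $L$ isomorphically onto $\hat E_{gx}$.*

The proof compares chords of orbits. It uses no differentiability of holonomies.

### 5.1. Estimates for chords

For $x\in\mathbb R^d$ and $q\in L^s$, put
$$\Delta_n(x,q)=g(A^n(x+q))-g(A^nx),\qquad M_n(q)=\sup_x|\Delta_n(x,q)|.$$
The function $M_n$ is continuous, even and subadditive, and $M_n(Aq)=M_{n+1}(q)$. Taylor's formula gives
$$\Delta_{n+1}=Df_{g(A^nx)}\Delta_n+O(|\Delta_n|^{1+\beta}).\tag{4}$$

Let $\pi_z$ be the projection onto $E'_z$ along $E_z\oplus E^u_z$. These projections are Hölder in $z$ and commute with $Df$. For $y\in W^s(z)$, let $\rho(z,y)$ be the Euclidean distance from $z$ to the closed set $W(y)$. Then
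$$\rho(z,y)\le|\pi_z(y-z)|+C|y-z|^{1+\beta}.\tag{5}$$
To see this, we may assume that $\ell=|y-z|$ is small. Lemma 2 for $W^s$ and Hölder continuity of $E$ give
$$y-z=e+\pi_z(y-z)+O(\ell^{1+\beta}),\qquad e\in E_y,\quad |e|\le C\ell.$$
The local leaf of $W$ at $y$ is a graph over $E_y$, so it contains a point $y-e+O(\ell^{1+\beta})$. This proves (5).

**Lemma 7.** *Fix $q\in L^s\setminus V$, and put*
$$\ell_n(x)=|\Delta_n(x,q)|,\qquad\rho_n(x)=\rho\big(g(A^nx),\,g(A^n(x+q))\big).$$
*Uniformly in $x$ and $0\le j\le n$:*

- *(a) $\rho_n(x)\le\ell_n(x)\le C\rho_n(x)$;*
- *(b) $\ell_j(x)\le C_\varepsilon e^{(-\lambda+\varepsilon)(n-j)}\ell_n(x)$ for every $\varepsilon>0$;*
- *(c) $|\Delta_n(x,v)|\le Ce^{Kj-cn}\ell_n(x)$ for all $v\in V$ with $|A^jv|\le1$.*

*Proof.* Write $a_N(z)=\|Df^N|_{E_z}\|$, $m_N(z)=m(Df^N|_{E'_z})$ and $c_0=(2\sup_z\|\pi_z\|)^{-1}$. We claim that for every $N$ there is $\delta_N>0$ such that, if $y\in W^s(z)$ and $\ell=|y-z|\le\delta_N$, then
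$$\rho(f^Nz,f^Ny)\ge c_0\,m_N(z)\,\rho(z,y),\tag{6}$$
$$|f^Ny-f^Nz|\le3a_N(z)\,\ell+C_N\,\rho(z,y).\tag{7}$$

For (6), put $r=\rho(f^Nz,f^Ny)\le C_N\ell$, and choose $y'\in W(y)$ with $|f^Ny'-f^Nz|=r$. Taylor's formula for $f^{-N}$ and (5) give
$$\rho(z,y)=\rho(z,y')\le\frac{r}{2c_0m_N(z)}+C_Nr^{1+\beta}.$$
This implies (6) for small $\delta_N$.

For (7), choose $y'\in W(y)$ nearest to $z$. Then $|y-y'|\le2\ell$, and by Lemma 2 the vector $y-y'$ is within $C\ell^{1+\beta}$ of $E_z$. Hence
$$|f^Ny-f^Ny'|\le2a_N(z)\ell+C_N\ell^{1+\beta}.$$
Also $|f^Ny'-f^Nz|\le C_N\rho(z,y)$, and (7) follows.

Now $\ell_n\to0$ uniformly in $x$. Since $f$ is bi-Lipschitz, $\ell_n$ and $\rho_n$ change by a bounded factor in one step. Since $q\notin V$ and $h$ is uniformly continuous, $\inf_x\rho_0(x)>0$. In particular, $\rho_j\ge ce^{-Kj}$.

By domination, choose $N$ with $3a_N\le\frac12c_0m_N$ everywhere. For all large $n$, (6) and (7) give
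$$\frac{\ell_{n+N}}{\rho_{n+N}}\le\frac12\,\frac{\ell_n}{\rho_n}+C.$$
This proves (a).

For (c), put $u_n=|\Delta_n(x,v)|$. Then $u_j\le C$, and $u_n\le\delta_N$ once $n-j$ exceeds a uniform constant. The endpoints of this chord lie on one leaf of $W$, so the last term in (7) vanishes. Thus $u_{n+N}/\rho_{n+N}\le\frac12u_n/\rho_n$ for large $n-j$. It follows that $u_n/\rho_n\le C2^{-(n-j)/N}/\rho_j$, which gives (c).

For (b), choose instead $N$ with $c_0\min_z m_N(z)\ge e^{(\lambda-\varepsilon)N}$. Iterate (6) and use (a). ∎

### 5.2. Extremal contraction spreads to every point

Call a sequence *$\lambda$-small* if it is $O(e^{(\lambda+\varepsilon)n})$ for every $\varepsilon>0$. Call it *negligible* if it is $O(e^{(\lambda-c)n})$ for some $c>0$.

**Lemma 8.** *Let $q\in L^s\setminus V$. Suppose that $\Delta_n(x_0,q)$ is $\lambda$-small for one point $x_0$. Then $M_n(q)$ is $\lambda$-small, and $M_n(v)$ is negligible for every $v\in V$.*

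*Proof.* Since $g-\mathrm{id}$ is periodic and Hölder,
$$|\ell_k(x)-\ell_k(x')|\le C\big(\|A\|^k\operatorname{dist}_{\mathbb T^d}(x,x')\big)^\beta.$$
The set $\{v\in V:|A^jv|\le1\}$ contains a ball whose radius grows exponentially in $j$. By polynomial density, there is therefore an integer $J_1\ge1$ with the following property. For every $x$ and $k$, some $v\in V$ satisfies
$$|A^{J_1k}v|\le1,\qquad\ell_k(x)\le\ell_k(x_0+v)+Ce^{\lambda k}.$$

With $c,K$ from Lemma 7(c), fix an integer $J\ge J_1$ such that $cJ\ge KJ_1$. Put $n=Jk$. The points $g(A^n(x_0+q))$ and $g(A^n(x_0+v+q))$ lie on the same leaf of $W$. So Lemma 7(c) gives
$$\rho_n(x_0+v)\le|\Delta_n(x_0,v)|+\ell_n(x_0)\le C\ell_n(x_0).$$
By Lemma 7(a),(b) and the hypothesis,
$$\ell_k(x_0+v)\le C_\varepsilon e^{(-\lambda+\varepsilon)(n-k)}e^{(\lambda+\varepsilon)n}\le C_\varepsilon e^{(\lambda+2J\varepsilon)k}.$$
Since $J$ is independent of $x$, $k$ and $\varepsilon$, the sequence $M_k(q)$ is $\lambda$-small. The second assertion follows from Lemma 7(c) with $j$ fixed. ∎

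Let $G$ be the set of $q\in L^s$ for which $M_n(q)$ is $\lambda$-small. It is a subgroup, and $AG=G$. By Lemma 1, the path component $V'$ of $0$ in $G$ is an $A$-invariant subspace.

We use two standard results.

- **Variational principle** [Mo, Theorem A.3]. For a continuous invertible linear cocycle $F_n$ over $f$, the limit of $\frac1n\log\min_z m(F_n(z))$ is the minimum, over ergodic measures, of the smallest Lyapunov exponent. The minimum is attained.
- **Stable manifold theorem** [Ru, §6]. Let $\chi<0$ be an exponent of an ergodic measure of a $C^{1+\alpha}$ diffeomorphism. For almost every $z$, the set of $y$ with $\limsup\frac1n\log d(f^ny,f^nz)\le\chi$ is an injectively immersed Euclidean space. Its dimension is the number of exponents at most $\chi$, counted with multiplicity.

**Lemma 9.** *The following hold.*

- *(a) $V\subsetneq V'$, and $M_n(v)$ is negligible for every $v\in V$.*
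- *(b) For every ergodic measure, the multiplicity of $\lambda$ as an exponent on $E'$ is at most $\dim V'-\dim V$.*
- *(c) $\sup\{M_n(q):q\in V',\ |q|\le1\}$ is $\lambda$-small.*

*Proof.* Take any ergodic measure for which $\lambda$ has multiplicity $j\ge1$ on $E'$. At least one exists by the variational principle. Its exponents on $E'$ are at least $\lambda$. By domination, its exponents on $E$ are smaller than $\lambda$.

Lift a small disc in the corresponding stable manifold through a typical point $z$. Apply $h$ and subtract $h(z)$. We obtain a topological disc $\mathcal D\subset L^s$ of dimension $\dim V+j$, containing $0$, such that $\Delta_n(h(z),q)$ is $\lambda$-small for every $q\in\mathcal D$.

By dimension, $\mathcal D\not\subset V$. Lemma 8 shows that $M_n(v)$ is negligible for $v\in V$, and that $V\cup\mathcal D\subset G$. This set is path-connected, so it lies in $V'$. Thus $\dim V'\ge\dim V+j$, which proves (a) and (b).

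For (c), fix $\varepsilon>0$. The closed sets
$$\{q\in V':M_n(q)\le le^{(\lambda+\varepsilon)n}\text{ for all }n\},\qquad l\in\mathbb N,$$
cover $V'$, so one of them has interior. Evenness and subadditivity give a bound of this form near $0$, and then on the unit ball. ∎

### 5.3. Constructing the derivative

For $q\in V'$, put
$$\xi_n(x,q)=\pi_{g(A^nx)}\Delta_n(x,q),\qquad F_n(x)=Df^n|_{E'_{gx}}.$$
Write $a_n\approx b_n$ if $a_n-b_n$ is negligible. By (3), for $\zeta\in E'_{gx}$,
$$F_n(x)\zeta\approx0\quad\Longrightarrow\quad\zeta=0.\tag{8}$$

By (4) and Lemma 9(c), $\xi_{n+1}=F_1(A^nx)\xi_n+r_n$, where $r_n$ is negligible uniformly in $x$ and in bounded $q$. By (3), the limit
$$\Lambda(x,q)=\lim_{n\to\infty}F_n(x)^{-1}\xi_n(x,q)\in E'_{gx}$$
exists. The convergence is exponential, with the same uniformity. So $\Lambda$ is continuous, and it is periodic in $x$. For fixed $q$, the approximants are Hölder in $x$ with a common exponent and at most exponentially growing constants. Hence $\Lambda(\cdot,q)$ is Hölder.

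Moreover,
$$F_n(x)\Lambda(x,q)-\xi_n(x,q)=\sum_{i\ge n}F_{i+1-n}(A^nx)^{-1}r_i.$$
Using (3) again, we obtain, uniformly in $x$ and bounded $q$,
$$\Lambda(A^nx,A^nq)=F_n(x)\Lambda(x,q)\approx\xi_n(x,q).\tag{9}$$

**Lemma 10.** *For every $x$, the map $\Lambda(x,\cdot):V'\to E'_{gx}$ is linear and has kernel $V$.*

*Proof.* For $w\in L^s$, the difference $\pi_{g(A^n(x+w))}-\pi_{g(A^nx)}$ is exponentially small. Exchanging these projections therefore has a negligible effect on a $\lambda$-small sequence.

For $v\in V$, Lemma 9(a) gives
$$\Delta_n(x+v,q)-\Delta_n(x,q)=\Delta_n(x+q,v)-\Delta_n(x,v)\approx0.$$
Hence $\xi_n(x+v,q)\approx\xi_n(x,q)$.

Suppose that $\sum c_i\Lambda(0,q_i)=0$ is a finite linear relation. By (9), $F_n(v)\sum c_i\Lambda(v,q_i)\approx0$ for every $v\in V$. By (8), the same relation holds at $v$. Since $V$ is dense in $\mathbb T^d$, it holds at every point. Consequently
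$$\Lambda(x,q)=T(x)\Lambda(0,q)$$
for linear maps $T(x)$ from the span of $\Lambda(0,V')$ to $\mathbb R^d$. Evaluating on a basis shows that $T$ is Hölder. The map $T(0)$ is the inclusion.

For $q,q'\in V'$, the identity $\Delta_n(0,q+q')=\Delta_n(0,q)+\Delta_n(q,q')$ gives
$$\xi_n(0,q+q')\approx\xi_n(0,q)+\xi_n(q,q').$$
Now $T(A^nq)-T(0)$ is exponentially small and $\Lambda(0,A^nq')$ is $\lambda$-small. So (9) gives
$$\xi_n(q,q')\approx T(A^nq)\Lambda(0,A^nq')\approx\Lambda(0,A^nq')\approx\xi_n(0,q').$$
By (8) and (9), $\Lambda(0,\cdot)$ is additive. Being continuous, it is linear, and so is every $\Lambda(x,\cdot)$.

If $q\in V$, then $\xi_n\approx0$, so $\Lambda(x,q)=0$. Conversely, suppose that $\Lambda(x,q)=0$ with $q\notin V$. By (9) and (5), $\rho_n(x)$ is negligible. Lemma 7(a),(b) then give $\ell_0(x)=0$, which contradicts injectivity of $g$. ∎

### 5.4. Proof of Proposition 6

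Put $\hat E_{gx}=\Lambda(x,V')$. By Lemma 10 and (9), this is a Hölder invariant subbundle of $E'$, and $\Lambda$ conjugates the action of $A$ on $V'/V$ to $Df|_{\hat E}$. By (9), $\sup_z\|Df^n|_{\hat E_z}\|$ is $\lambda$-small. Together with (3), this shows that all eigenvalues on $V'/V$ have modulus $e^\lambda$. By domination,
$$\sup_z\|Df^n|_{E_z}\|\quad\text{is negligible}.\tag{10}$$

*Item 1.* Since $g-\mathrm{id}$ is periodic, $\int_{\mathbb T^d}\Delta_n(x,v)\,dx=A^nv$. So $A^nv$ is negligible for $v\in V$, and the eigenvalues on $V$ have modulus less than $e^\lambda$. Thus $V'=V\oplus L$ for an invariant subspace $L$ on which all eigenvalues have modulus $e^\lambda$.

If $\hat E=E'$, put $E''=0$. Otherwise, Lemma 9(b) shows that all exponents on $E'/\hat E$ exceed $\lambda$, for every ergodic measure. By the variational principle, the conorm of the $n$th iterate on this quotient is at least $C^{-1}e^{(\lambda+c)n}$. So an iterate of the graph transform contracts the affine space of continuous complements of $\hat E$ in $E'$. Its fixed point is an invariant complement $E''$ with the stated bound. The splitting $E\oplus\hat E\oplus E''$ is therefore dominated.

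*Item 2.* Let $W'$ be the foliation tangent to $E\oplus\hat E$. For $y\in W'(z)$, the sequence $|f^ny-f^nz|$ is $\lambda$-small. By Lemmas 8 and 9(a), the path-connected set $h(W'(z))-h(z)$ lies in $G$, hence in $V'$. Since $\dim W'=\dim V'$, the images of the leaves are open in the cosets of $V'$. They partition these connected cosets, so each image is a whole coset.

*Item 3.* Let $q\in L$ with $|q|\le1$. The $E^u$-component of $\Delta_n(x,q)$ is $O(|\Delta_n|^{1+\beta})$ by Lemma 2, so it is negligible. By (4), its $E$-component satisfies
$$e_{n+1}=Df\,e_n+O(|\Delta_n|^{1+\beta}),$$
so it is negligible by (10). These estimates are uniform. Using (9) and replacing $A^nx$ by $x$, we get
$$|g(x+A^nq)-g(x)-\Lambda(x,A^nq)|\le Ce^{(\lambda-c)n}.\tag{11}$$

Given a small nonzero $q'\in L$, let $n$ be the largest integer with $|A^{-n}q'|\le1$. Then $|q'|\ge C_\varepsilon^{-1}e^{(\lambda-\varepsilon)n}$, and $n\to\infty$ as $q'\to0$. Take $\varepsilon<c$ and $q=A^{-n}q'$ in (11). This gives
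$$g(x+q')-g(x)=\Lambda(x,q')+o(|q'|).$$
Together with Lemma 10, this proves item 3. ∎

## 6. Proof of Theorem A in finite regularity

Since $A$ is irreducible, Proposition 5 shows that $h(W^{ss})$ is parallel to an invariant subspace, which we call $L^{ss}$. It is polynomially dense by Lemma 3, and so is every subspace containing it.

If $E^{ws}\ne0$, apply Proposition 6 with $E=E^{ss}$. By its second item, we may repeat with $E\oplus\hat E$ in place of $E$ until $E^s$ is exhausted. By its first item, the successive subspaces $L$ have strictly increasing moduli, all larger than the moduli on $L^{ss}$. They are therefore exactly the remaining stable Lyapunov spaces of $A$.

Apply the same argument to $f^{-1}$. This proves item 1 and constructs the bundles $E_i$.

The map $g$ has Hölder partial derivatives along every $L_i$. It is therefore continuously differentiable along $L^c$, with derivative $\Lambda_x$ as stated. Differentiating $fg=gA$ gives the conjugacy identity. For any sum of the $L_i$, the $g$-images of its cosets form the required foliation. This proves item 2.

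For item 3, let $z=g(x)$ and $z'=g(x+q+v+w)$, with $q\in L^c$, $v\in L^{ss}$ and $w\in L^{uu}$. Then
$$z'-z=\Delta_0(x,q)+\Delta_0(x+q,v)+\Delta_0(x+q+v,w),$$
where $\Delta_0(x,a)=g(x+a)-g(x)$ for any $a\in\mathbb R^d$.

As $z'\to z$, the first term is $\Lambda_xq+o(|q|)$. By Lemma 2, the other two, when nonzero, make angles tending to zero with $E^{ss}_z$ and $E^{uu}_z$. By transversality, each of the three terms is $O(|z'-z|)$. If $\pi^c_z$ is the projection onto $E^c_z$ along the strong bundles, it follows that
$$\pi_z^c(z'-z)=\Lambda_xq+o(|z'-z|).$$
Since $q=h^c(z')-h^c(z)$, we obtain
$$Dh^c_z=\Lambda_{h(z)}^{-1}\pi^c_z.$$
This derivative is Hölder and surjective, with kernel $E^{ss}_z\oplus E^{uu}_z$. Only the $C^\infty$ assertion remains.

## 7. The smooth case

Assume that $f$ is $C^\infty$. We use the following classical facts.

- The stable leaves are uniformly $C^\infty$. The derivatives of each order of $f^n$ along local stable leaves are bounded uniformly in $n\ge0$. The foliation $W^{ss}$ is $C^\infty$ inside each stable leaf, by the $C^r$ section theorem [HPS].
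- A smooth diffeomorphism with a globally attracting hyperbolic fixed point is smoothly conjugate to a polynomial diffeomorphism $P$ of $\mathbb R^b$ fixing $0$, whose iterates $P^n$, $n\in\mathbb Z$, have bounded degree [St, GK]. The coefficients of $P^{-n}$ are then $O(e^{Kn})$, because composition with $P^{-1}$ acts linearly on jets at $0$. We call such a $P$ a *normal form*.
- A continuous action of a Lie group by $C^\infty$ diffeomorphisms is a $C^\infty$ action [MZ, Chapter V].
- A function that is uniformly $C^\infty$ along both $W^s$ and $W^u$ is $C^\infty$ [J].

Put $p=g(0)$ and $\tau_x(z)=g(h(z)+x)$. Then $f\tau_x=\tau_{Ax}f$. For $k\in\mathbb Z^d$, the map $\tau_k$ is translation by $k$.

**Lemma 11.** *Let $V_0\subsetneq L^s$ and $U\subset L^s$ be $A$-invariant subspaces, with $U$ polynomially dense. Let $\phi:W^s(p)\to\mathbb R^b$ be a smooth surjective submersion whose fibers are the sets $g(x+V_0)$, $x\in L^s$. Suppose that:*

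- *$\phi f=P\phi$ for a normal form $P$;*
- *the maps $\phi\tau_u$, for $u\in U$ with $|u|\le1$, are smooth and bounded in every $C^r$ norm on compact subsets of $W^s(p)$.*

*Then $h$ modulo $V_0\oplus L^u$ is $C^\infty$ on $\mathbb R^d$.*

*Proof.* Define $\Theta_x=\phi\tau_{-x}:W^s(gx)\to\mathbb R^b$. Fix $R$, and let $z\in W^s(gx)$ satisfy $|h(z)-x|\le R$. We first show that $\Theta_x$ is smooth near $z$, with bounds independent of $x$ and $z$.

By polynomial density, choose $x_n=u_n+k_n$ with
$$u_n\in U,\qquad k_n\in\mathbb Z^d,\qquad|A^nu_n|\le1,\qquad|x_n-x|\le Ce^{-cn}.$$
The map $\tau_{x_n-x}$ takes $W^s(gx)$ to $W^s(gx_n)$ and is exponentially close to the identity. For large $n$, parametrize these two leaves near $z$ as graphs $\sigma,\sigma_n$ over a ball of fixed small radius in $z+E^s_z$. These parametrizations have uniformly bounded derivatives of every order, and $\|\sigma_n-\sigma\|_{C^0}\le Ce^{-cn}$. Hölder continuity of $g$ and $h$ gives
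$$\|\Theta_{x_n}\sigma_n-\Theta_x\sigma\|_{C^0}\le Ce^{-cn}.\tag{12}$$

On the other hand,
$$\Theta_{x_n}(y)=P^{-n}\circ(\phi\tau_{-A^nu_n})\circ f^n(y-k_n).$$
For $y$ in the image of $\sigma_n$, the point $f^n(y-k_n)$ lies in a fixed compact subset of $W^s(p)$, since its $h$-image is $A^nu_n+A^n(h(y)-x_n)$. Hence
$$\|\Theta_{x_n}\sigma_n\|_{C^r}\le C_re^{Kn},\tag{13}$$
where **$K$ does not depend on $r$**.

Interpolate between (12) and (13). The difference of consecutive maps $\Theta_{x_n}\sigma_n$ has $C^l$ norm at most
$$C_r\exp\big(-cn(1-l/r)+Knl/r\big).$$
For fixed $l$ and large $r$, this is summable. This proves the asserted smoothness of $\Theta_x$.

The map $\phi g$ induces a homeomorphism $\psi:L^s/V_0\to\mathbb R^b$. Consider the continuous action $T_q=\psi(\psi^{-1}(\cdot)+q)$ on $\mathbb R^b$. Since $T_q\phi=\Theta_{-q}$ and $\phi$ is a surjective submersion, each $T_q$ is smooth. So the action is smooth. Its orbit map $\psi(q)=T_q(\psi(0))$ is a smooth bijection of constant rank, hence a diffeomorphism.

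Finally, $\psi^{-1}\Theta_x(y)=h(y)-x$ modulo $V_0$. Thus $h$ modulo $V_0\oplus L^u$ is uniformly smooth along $W^s$. It is constant along $W^u$, so Journé's theorem applies. ∎

**End of the proof of Theorem A.** Suppose that $E^{ws}\ne0$. The leaf space $W^s(p)/W^{ss}$ is homeomorphic to $L^s/L^{ss}$. By Lemma 2, each strong leaf meets a sufficiently small foliation box in at most one plaque. So the leaf space is a smooth manifold and the quotient map is a submersion.

On this quotient, $f$ has a globally attracting hyperbolic fixed point. Let $\phi$ be the quotient map followed by normal form coordinates. Apply Lemma 11 with $V_0=U=L^{ss}$, noting that $\phi\tau_u=\phi$. The $L^{ws}$-component of $h$ is therefore $C^\infty$. The same argument for $f^{-1}$ treats the $L^{wu}$-component. ∎

**Proof of Theorem C.** If $h$ is a diffeomorphism, it carries (1) to a dominated splitting for $A$. Such a splitting consists of sums of Lyapunov spaces, so the strong foliations are jointly integrable.

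Conversely, assume joint integrability. Let $L_-$ and $L_+$ be the Lyapunov spaces of weakest contraction and weakest expansion. Both lie in $L^c$. Let $E_\pm$ be the corresponding bundles of Theorem A. Their exponents are opposite, because the spectrum of the symplectic map $Df_p$ is symmetric under inversion.

Let $H$ be the sum of $E^{ss}$, $E^{uu}$ and all the other $E_i$. Vectors in $H\cap E^s$ contract exponentially faster than vectors in $E_+$ expand. Invariance of the symplectic form shows that $H\cap E^s$ is symplectically orthogonal to $E_-\oplus E_+$. Using $f^{-1}$, the same holds for $H\cap E^u$. By dimension, $E_-\oplus E_+$ is the symplectic orthogonal of $H$.

Let $h^0$ be the $(L_-\oplus L_+)$-component of $h$. By Theorem A, it is a smooth submersion with kernel $H$. So $H$ and $E_-\oplus E_+$ are smooth bundles. For $q\in L_-\oplus L_+$, the vector field
$$z\longmapsto\Lambda_{h(z)}q=\big(Dh^0_z|_{E_-\oplus E_+}\big)^{-1}q$$
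is therefore smooth. Its integral curves are $t\mapsto\tau_{tq}(z)$. Thus $(q,z)\mapsto\tau_q(z)$ is a smooth action of $L_-\oplus L_+$.

Apply Lemma 11 with $V_0=0$, $U=L_-$, and normal form coordinates $\phi$ on $W^s(p)$. The stable component of $h$ is smooth. By symmetry, so is the unstable component.

The critical set of $h$ is closed and invariant under the smooth action $\tau$, all of whose orbits are dense in $\mathbb T^d$. By Sard's theorem it is not the whole torus, so it is empty. Hence $h$ is a diffeomorphism. ∎

## 8. Perturbations of reducible automorphisms

The question in [KS] assumes density of the linear foliations rather than irreducibility. Our proof covers that setting too.

**Proposition 12.** *Let $A$ be a hyperbolic automorphism with a dominated splitting $L^{ss}\oplus L^{ws}\oplus L^{wu}\oplus L^{uu}$, where $L^{ss}$ and $L^{uu}$ are dense in $\mathbb T^d$. Let $f$ be $C^{1+\alpha}$ and sufficiently $C^1$-close to $A$, with the corresponding splitting (1). If $W^{ss}$ and $W^{uu}$ are jointly integrable, all conclusions of Theorem A hold.*

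*Proof.* For such perturbations, $E^{wu}$ is tangent to a foliation that $h$ maps to the linear foliation parallel to $L^{wu}$ [GKS, Lemma 2.1]. By transversality, a small plaque of $h(W^{uu})$, translated into $L^u$, projects injectively to $L^u/L^{wu}$. Invariance of domain gives $Y+L^{wu}=L^u$.

The subspace $Y$ is invariant, and the spectra on $L^{wu}$ and $L^{uu}$ are disjoint. Hence $Y\supset L^{uu}$, and $Y$ is dense. Likewise, the span of the displacements along $h(W^{ss})$ contains $L^{ss}$.

Proposition 5 now applies to both $f$ and $f^{-1}$. By dimension, the resulting subspaces are $L^{ss}$ and $L^{uu}$. They are dense sums of generalized eigenspaces of an integer matrix, so they are polynomially dense by Lemma 3. The proof of Theorem A makes no other use of irreducibility. ∎

## References

[ACW] A. Avila, S. Crovisier, A. Wilkinson, *Minimality of strong foliations of Anosov and partially hyperbolic diffeomorphisms*, arXiv:2504.01085.

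[GaS] S. Gan, Y. Shi, *Rigidity of center Lyapunov exponents and su-integrability*, Comment. Math. Helv. 95 (2020).

[GKS] A. Gogolev, B. Kalinin, V. Sadovskaya, *Local rigidity for Anosov automorphisms*, Math. Res. Lett. 18 (2011).

[GS] A. Gogolev, Y. Shi, *Joint integrability and spectral rigidity for Anosov diffeomorphisms*, arXiv:2207.00704.

[GK] M. Guysinsky, A. Katok, *Normal forms and invariant geometric structures for dynamical systems with invariant contracting foliations*, Math. Res. Lett. 5 (1998).

[HPS] M. Hirsch, C. Pugh, M. Shub, *Invariant Manifolds*, Lecture Notes in Math. 583, Springer, 1977.

[J] J.-L. Journé, *A regularity lemma for functions of several variables*, Rev. Mat. Iberoamericana 4 (1988).

[KS] B. Kalinin, V. Sadovskaya, *Rigidity of strong and weak foliations*, arXiv:2509.13986.

[MZ] D. Montgomery, L. Zippin, *Topological Transformation Groups*, Interscience, 1955.

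[Mo] I. D. Morris, *Mather sets for sequences of matrices and applications to the study of joint spectral radii*, Proc. London Math. Soc. 107 (2013).

[Ru] D. Ruelle, *Ergodic theory of differentiable dynamical systems*, Publ. Math. IHÉS 50 (1979).

[St] S. Sternberg, *Local contractions and a theorem of Poincaré*, Amer. J. Math. 79 (1957).
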